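\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{xspace}
\usepackage{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\tdlc}{t.d.l.c.\xspace}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bG}{\mathbf G}
\newcommand{\RR}{\mathbf R}
\newcommand{\EE}{\mathbb E}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{de}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{Totally disconnected locally compact groups\\ with a dense arithmetic subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}
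\maketitle

\begin{abstract}
Let $k$ be a non-Archimedean local field of any characteristic and let $n\geq 3$. We show that every commensurated subgroup of a cocompact lattice in $\SL_n(k)$ is finite or of finite index. More generally, we prove the Margulis--Zimmer conjecture for irreducible cocompact lattices in products of simple groups over such fields whose relative root systems are of type $A_n$ ($n \geq 2$), $D_n$, $E_n$ or $F_4$. It follows that a non-discrete totally disconnected locally compact group in which such a lattice is dense is, modulo a compact normal subgroup, a product of simple algebraic groups.
\end{abstract}

\tableofcontents

\section{Introduction}

A subgroup $\Lambda$ of a group $\Gamma$ is \textbf{commensurated} if $\Lambda\cap\gamma\Lambda\gamma^{-1}$ has finite index in $\Lambda$ for all $\gamma\in\Gamma$. These are exactly the preimages of compact open subgroups under homomorphisms from $\Gamma$ to totally disconnected locally compact (\tdlc) groups. Caprace and Stulemeijer \cite{CS15} proved that a \tdlc group with a linear \emph{open} subgroup is assembled from discrete, compact and simple algebraic pieces. We reach a conclusion of the same kind with no assumption on the open subgroups, starting instead from a \emph{dense} subgroup which is a lattice of higher rank.

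All local fields in this paper are non-Archimedean, and their characteristic is arbitrary. A group is \textbf{of type ADEF} if it is of the form $\bG(k)$, where $k$ is a local field and $\bG$ is an absolutely simple, simply connected $k$-group whose relative root system is $A_n$ ($n\geq 2$), $D_n$ ($n\geq4$), $E_6$, $E_7$, $E_8$ or $F_4$. The basic examples are the groups $\SL_n(D)$, with $n\geq 3$ and $D$ a central division algebra over $k$. Given a product $G=G_1\times\dots\times G_r$ and $I\subseteq\{1,\dots,r\}$, we write $G_I=\prod_{i\in I}G_i$. A lattice in $G$ is \textbf{irreducible} if its projection to $G_I$ is dense for every proper subset $I$. This is no condition when $r=1$.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be an irreducible cocompact lattice in a product $G=G_1\times\dots\times G_r$ of groups of type ADEF. Let $H$ be a non-discrete \tdlc group and $\varphi\colon\Gamma\to H$ a homomorphism with dense image. Then there are a proper, possibly empty, subset $I\subset\{1,\dots,r\}$ and a continuous open surjective homomorphism
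$$\pi\colon H\to G_I/Z(G_I)$$
such that:
\begin{enumerate}[(i)]
\item the kernel of $\pi$ is compact;
\item $\pi\circ\varphi$ is the natural projection of $\Gamma$ to $G_I/Z(G_I)$.
\end{enumerate}
\end{theorem}

For discrete $H$, the corresponding statement is Margulis' normal subgroup theorem. In the late 1970s, Margulis and Zimmer conjectured that the latter extends to commensurated subgroups: in an $S$-arithmetic group of higher rank, such a subgroup should be finite or $S'$-arithmetic for some $S'\subseteq S$. We refer to Shalom and Willis \cite{SW13} for the history, and for the formulation over arbitrary global fields. We obtain the following cases of the conjecture.

\begin{cor}\label{cor:MZ}
Let $\mathcal K$ be a global field, $\bG$ an absolutely simple, simply connected, anisotropic $\mathcal K$-group, and $S$ a finite set of places containing the Archimedean ones. Assume that for each $v\in S$ the group $\bG(\mathcal K_v)$ is either compact or of type ADEF, the latter occurring at least once. Then every commensurated subgroup of an $S$-arithmetic subgroup of $\bG(\mathcal K)$ is finite or $S'$-arithmetic for some $S'\subseteq S$.
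\end{cor}

The hypothesis on the places is automatic, as soon as one of them is isotropic, for the norm one group of a division algebra of odd degree over a global function field, and for the totally definite groups of types $F_4$, $E_7$ and $E_8$; see Example~\ref{ex:arith}.

The published results on the conjecture that we know of concern non-uniform lattices over number fields. Venkataramana \cite{Ven87} treated $\bG(\mathbf Z)$ for $\mathbf Q$-groups of $\mathbf Q$-rank at least two, and Shalom and Willis \cite{SW13} treated Chevalley groups. Recently Shalom, Venkataramana and Willis \cite{SVW26} settled the case of all irreducible non-uniform lattices in real semisimple Lie groups of higher rank, together with $S$-arithmetic extensions. Brody, Fisher, Mj and van Limbeek \cite{BFMvL} relate the conjecture to the Greenberg--Shalom question on discrete groups with dense commensurator. The method of \cite{SW13} uses bounded generation by unipotent subgroups to show that, under any homomorphism to a \tdlc group, the group of integral points normalises a compact open subgroup. For our lattices the group of integral points is finite, and $\Gamma$ itself does not have that property, as the inclusion $\Gamma\to G$ shows. We are not aware of any earlier proof of the conjecture for a lattice covered by Theorem~\ref{thm:main}.

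The case of one factor deserves a separate statement.

\begin{cor}\label{cor:simple}
Let $\Gamma$ be a cocompact lattice in a group of type ADEF, for instance in $\SL_n(k)$ with $n\geq3$.
\begin{enumerate}[(i)]
\item Every commensurated subgroup of $\Gamma$ is finite or of finite index.
\item Every homomorphism from $\Gamma$ to a \tdlc group has discrete or relatively compact image.
\item Every action of $\Gamma$ on a connected locally finite graph has finite vertex stabilisers or finite orbits.
\end{enumerate}
\end{cor}

By \cite[Corollary~1.4]{CS15}, a non-discrete, compactly generated, topologically simple \tdlc group is algebraic if it is locally linear. Here is the counterpart of that criterion for dense subgroups.

\begin{cor}\label{cor:top}
Let $\Gamma$ and $G$ be as in Theorem~\ref{thm:main}. A non-discrete topologically simple \tdlc group that has a dense subgroup isomorphic to a quotient of $\Gamma$ is isomorphic to $G_i/Z(G_i)$ for some $i$.
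\end{cor}

We do not prove the full conjecture. Factors of rank one, and factors whose relative root system is $B_n$, $C_n$, $BC_n$ or $G_2$, are not covered; Remark~\ref{rem:types} explains why.

The proof goes as follows. Fix a compact open subgroup $U\le H$. The growth of the index $[U:U\cap\varphi(\gamma)U\varphi(\gamma)^{-1}]$ along typical flats defines a Lyapunov exponent $\lambda$. If $\lambda$ vanishes, then property~(T) and the normal subgroup theorem apply; this pattern is familiar from the work of Brown, Fisher and Hurtado on Zimmer's conjecture \cite{BFH22}. If it does not, we attach a closed subgroup of $H$ to each point of a flag variety, in such a way that its Haar measure is expanded at the rate $\lambda$. This is a version for cocycles of the theorem of Baumgartner and Willis \cite{BW04} which computes the scale of an element on its contraction group. The resulting volume cocycle is cohomologous to a character, and the transfer function yields densities on the flag variety that are invariant under $\varphi^{-1}(U)$. The main point is a sharp bound for the tail of the transfer function. It makes one of those densities so close to a finite invariant measure that $\varphi^{-1}(U)$ must be bounded.

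\section{Algebraic groups over local fields}\label{sec:alg}

In this section $G=\bG(k)$ is a single group of type ADEF. We refer to \cite[Chapter~I]{Mar91} and \cite{Tit79} for its structure.

\subsection{Roots and parabolic subgroups}

Let $A$ be the group of $k$-points of a maximal split torus, $Z$ its centraliser in $G$, and $\fa$ the real span of its cocharacters. There is a homomorphism $\nu\colon Z\to\fa$, with compact kernel and discrete image, such that $\langle\beta,\nu(z)\rangle=\log|\beta(z)|$ for all roots $\beta$ and all $z\in A$. From now on roots are regarded as linear forms on $\fa$, and for a function $\eta$ on $\fa$ we abbreviate $\eta(\nu(z))$ to $\eta(z)$. Fix a system of simple roots, with closed Weyl chamber $\fa^+$, and put $Z^+=\nu^{-1}(\fa^+)$. Let $K$ be a special maximal compact subgroup adapted to $A$. Then $G=KZ^+K$, and $G=KQ$ for every standard parabolic subgroup $Q$. Let $2\rho$ be the sum of the positive roots, counted with multiplicities.

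For a simple root $\alpha$, with coroot $\alpha^\vee$ and reflection $s_\alpha$, we use the following notation.
\begin{itemize}
\item $Q_\alpha$ is the standard parabolic subgroup whose Levi subgroup has the roots $\pm\alpha$. Its unipotent radical is $N_\alpha$, and that of the opposite parabolic is $N_\alpha^-$.
\item $L_\alpha$ is the isotropic simple factor of that Levi subgroup. It has rank one.
\item $2\rho_\alpha$ is $\alpha$ times its multiplicity, and $\rho^\alpha=\rho-\rho_\alpha$.
\end{itemize}
The form $\rho^\alpha$ is $s_\alpha$-invariant. It extends to a homomorphism $Q_\alpha\to\RR$, and $e^{2\rho^\alpha}$ is the modulus of the action of $Q_\alpha$ on $N_\alpha$.

An element $a\in A$ is \textbf{$\alpha$-singular} if it is the value, at the inverse of a uniformiser, of a cocharacter which is orthogonal to $\alpha$ and positive on the other simple roots. In that case $a$ centralises $L_\alpha$, we have $Q_\alpha=C_G(a)N_\alpha$, and $a^{-n}ua^n\to1$ as $n\to+\infty$ for all $u\in N_\alpha$.

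\subsection{Unitary representations}

The group $G$ has property~(T), see \cite[Theorem~1.6.1]{BHV}. By the Howe--Moore theorem \cite{HM79}, the coefficients of a unitary representation of $G$ without non-zero invariant vectors vanish at infinity. We write $m_V$ for the Haar probability measure of a compact group $V$. The next statement goes back to Cowling and Howe; see \cite{Oh02} for a systematic treatment.

\begin{prop}\label{prop:tempered}
Let $\pi$ be a unitary representation of $G$ without non-zero invariant vectors, and let $\alpha$ be a simple root. Let $V\le L_\alpha$ be a compact open subgroup, and let $\ell\in A\cap L_\alpha$ satisfy $\alpha(\ell)>0$. Then there is a constant $C$ such that, for all $n\geq0$,
$$\|\pi(m_V)\,\pi(\ell^{-n})\,\pi(m_V)\|\le C(1+n)\,e^{-n\rho_\alpha(\ell)}.$$
\end{prop}

\begin{proof}
In a Dynkin diagram of one of the permitted types, $\alpha$ is joined to some simple root $\beta$ by a single edge. The isotropic factor of the Levi subgroup attached to $\{\alpha,\beta\}$ is simply connected of relative type $A_2$. By the classification over local fields \cite{Tit79}, its group of points is $\SL_3(D)$ for a finite-dimensional division algebra $D$ over $k$. Hence $G$ contains $\SL_2(D)\ltimes D^2$ as a closed subgroup, with $\SL_2(D)=L_\alpha$.

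By the Howe--Moore theorem, $D^2$ fixes no non-zero vector. The group $L_\alpha$ is transitive on the non-trivial characters of $D^2$, and the stabiliser of such a character is amenable, being contained in a minimal parabolic subgroup. By Mackey's imprimitivity theorem, $\pi|_{L_\alpha}$ is induced from that stabiliser. It is therefore weakly contained in the regular representation. By \cite[Theorem~2]{CHH88}, the coefficients of $V$-invariant unit vectors are then bounded by a constant multiple of the Harish-Chandra function of $L_\alpha$. The value of that function at $\ell^{\pm n}$ is $O((1+n)e^{-n\rho_\alpha(\ell)})$.
\end{proof}

The following result is in the spirit of Sullivan's lower bound for the dimension of a conformal density \cite{Sul79}. For $\psi=2\rho^\alpha$, a function $f$ as in the statement is a finite $\Lambda$-invariant measure on $G/Q_\alpha$.

\begin{prop}\label{prop:density}
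Let $\Lambda\le G$ be an unbounded Zariski-dense subgroup. There is $\varepsilon>0$ with the following property. Let $\alpha$ be a simple root and $\psi\colon Q_\alpha\to\RR$ a continuous homomorphism such that $\psi\geq 2(1-\varepsilon)\rho^\alpha$ on $Z^+$. Then there is no locally integrable function $f\colon G\to(0,\infty)$ satisfying
$$f(\gamma gq)=e^{-\psi(q)}f(g)\qquad(\gamma\in\Lambda,\ g\in G,\ q\in Q_\alpha).$$
\end{prop}

\begin{proof}
There are finitely many simple roots, so we may fix $\alpha$. Put $Q=Q_\alpha$.

We first check that $\Lambda$ preserves no probability measure on $G/Q$. Consider the line $\bigwedge^{\dim N_\alpha}\mathrm{Lie}(N_\alpha)$ in the corresponding exterior power of $\mathrm{Lie}(G)$, and let $E$ be an irreducible quotient of the submodule that it generates. We obtain a continuous equivariant map $G/Q\to\mathbf P(E)$. An element $z\in Z^+$ has determinant $1$ on $E$ and an eigenvalue of modulus $e^{2\rho^\alpha(z)}$, so $\Lambda$ is unbounded in $\PGL(E)$. Every subgroup of finite index in $\Lambda$ is Zariski-dense, hence irreducible on $E$. By Furstenberg's lemma (see \cite[Corollary~3.2.2]{Zim84}, whose proof is valid over any local field), $\Lambda$ preserves no probability measure on $\mathbf P(E)$.

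Let $\tau$ be the quasi-regular representation of $G$ on $L^2(G/Q)$. We realise it on functions satisfying $v(gq)=e^{-\rho^\alpha(q)}v(g)$, with the norm of $L^2(K)$. The abstract group $\Lambda$ has no almost invariant vectors in $\tau$, since a weak-$*$ limit of the measures $|v_n|^2$ would be invariant. Hence there is a finitely supported symmetric probability measure $m$ on $\Lambda$ with $\|\tau(m)\|<1$. There is also $C_0$ such that $\rho^\alpha(z)\le C_0n$ whenever $z\in Z^+$ and $KzK$ meets the support of $m^{*n}$. Choose $\varepsilon>0$ with $e^{-\varepsilon C_0}>\|\tau(m)\|$.

Suppose that $f$ exists. As $K$ is open, there is a vector $v\in L^2(G/Q)$ with $v|_K=f^{1/2}|_K$. For $\gamma\in\Lambda$ and $x\in K$, write $\gamma x=x'q$ with $x'\in K$ and $q\in Q$. Then $f(x)=e^{-\psi(q)}f(x')$, and therefore
$$v(\gamma x)v(x)=f(x)\exp\big(\tfrac12\psi(q)-\rho^\alpha(q)\big).$$
Write $\gamma=k_1zk_2$ with $k_1,k_2\in K$ and $z\in Z^+$. Let $\Omega=(N_\alpha^-\cap K)(Q\cap K)$, an open subset of $K$. If $k_2x=up\in\Omega$, then $\gamma x=k_1(zuz^{-1})zp$, and $zuz^{-1}$ lies in a compact set independent of $\gamma$ and $x$. For such $x$ we thus have
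$$\tfrac12\psi(q)-\rho^\alpha(q)\ \geq\ \tfrac12\psi(z)-\rho^\alpha(z)-O(1)\ \geq\ -\varepsilon\rho^\alpha(z)-O(1).$$
Since $f>0$, the integral of $f$ over $k_2^{-1}\Omega$ is bounded below independently of $k_2$. So there is $c_0>0$ with $\langle\tau(\gamma^{-1})v,v\rangle\geq c_0e^{-\varepsilon\rho^\alpha(z)}$ for all $\gamma\in\Lambda$. Integrating against $m^{*n}$ gives $\|\tau(m)\|^n\|v\|^2\geq c_0e^{-\varepsilon C_0n}$, which is false for large $n$.
\end{proof}

\subsection{Invariant norms}

The next lemma selects a wall across which a given norm is as smooth as possible. What matters is that the same constant $c$ occurs in both assertions.

\begin{lem}\label{lem:norm}
Let $\lambda$ be a norm on $\fa$ which is invariant under the Weyl group. There is $c>0$ such that the following hold.
\begin{enumerate}[(i)]
\item For every $c'>c$ there are a simple root $\alpha$ and a point $b$ in the interior of $\fa^+$ such that, with $a=\frac12(b+s_\alpha b)$,
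$$\lambda(b)-\lambda(a)<2c'\rho_\alpha(b).$$
\item Let $\alpha$ be a simple root, and let $a\in\fa^+$ be annihilated by $\alpha$ and by no other simple root. If $\chi$ is a linear form with $\chi\le\lambda$, $\chi(a)=\lambda(a)$ and $\chi(\alpha^\vee)=0$, then $\chi\geq2c\rho^\alpha$ on $\fa^+$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a linear form \emph{dominant} if it is non-negative on all simple coroots. Since the root system is irreducible, a non-zero dominant form is positive on $\fa^+\smallsetminus\{0\}$.

Let $\mathcal E$ be the set of linear forms $\eta\le\lambda$ such that $\eta(x)=\lambda(x)$ for some $x$ in the interior of $\fa^+$. For such $\eta$ and $x$, the inequality $\eta(s_\alpha x)\le\lambda(s_\alpha x)=\eta(x)$ gives $\eta(\alpha^\vee)\geq0$. Thus $\mathcal E$ consists of dominant forms, and it is bounded away from $0$. Hence
$$c=\inf\Big\{\frac{\eta(\kappa)}{2\rho(\kappa)}\ :\ \eta\in\mathcal E,\ 0\neq\kappa\in\fa^+\Big\}$$
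is positive.

(i) Some $\eta\in\mathcal E$ is such that $\eta-2c'\rho$ takes a negative value on $\fa^+$, and so is not dominant. Let $\alpha$ be a simple root with $\eta(\alpha^\vee)<2c'\rho(\alpha^\vee)=2c'\rho_\alpha(\alpha^\vee)$, and let $b$ be an interior point with $\eta(b)=\lambda(b)$. As $b-a$ is a positive multiple of $\alpha^\vee$ and $\rho_\alpha(a)=0$, we get
$$\lambda(b)-\lambda(a)\le\eta(b-a)<2c'\rho_\alpha(b-a)=2c'\rho_\alpha(b).$$

(ii) Every interior point $x$ of $\fa^+$ has a supporting form in $\mathcal E$, so
\begin{equation}\label{eq:norm}
\lambda(x+\kappa)-\lambda(x)\geq2c\rho(\kappa)\qquad(\kappa\in\fa^+).
\end{equation}
By continuity this holds for all $x\in\fa^+$. Let $\kappa\in\fa^+$. Both $\chi$ and $\rho^\alpha$ are $s_\alpha$-invariant and $\frac12(\kappa+s_\alpha\kappa)\in\fa^+$, so we may assume that $\alpha(\kappa)=0$. After scaling $\kappa$, we may also assume that $a-\kappa\in\fa^+$. Then \eqref{eq:norm} yields
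\[\chi(\kappa)=\chi(a)-\chi(a-\kappa)\geq\lambda(a)-\lambda(a-\kappa)\geq2c\rho(\kappa)=2c\rho^\alpha(\kappa).\qedhere\]
\end{proof}

\section{Contraction groups}\label{sec:contraction}

In Sections~\ref{sec:contraction} and~\ref{sec:volume} we fix $G=G_1\times\dots\times G_r$ and $\Gamma$ as in Theorem~\ref{thm:main}, a homomorphism $\varphi\colon\Gamma\to H$ with dense image in a \tdlc group, and a compact open subgroup $U\le H$. Since $\Gamma$ has property~(T), its abelianisation is finite, so $H$ is unimodular. We let $\Gamma$ act through $\varphi$ on the countable set $Y=H/U$. The base point of $Y$ is denoted by $o$.

\subsection{Indices}

For a non-empty subset $T\subseteq Y$, let $U_T$ be its pointwise stabiliser in $H$; we write $U_y$ for $U_{\{y\}}$. For a finite subset $S\subseteq Y$, put
$$\iota(S\mid T)=\log[U_T:U_{S\cup T}].$$
This quantity behaves like a conditional entropy. It is increasing in $S$ and decreasing in $T$, and it satisfies the chain rule
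$$\iota(S\cup S'\mid T)=\iota(S\mid T)+\iota(S'\mid S\cup T).$$
In particular $d(y,z)=\iota(z\mid y)$ satisfies the triangle inequality. It is symmetric because $H$ is unimodular, so it is an $H$-invariant pseudo-metric on $Y$.

For a closed subgroup $M\le H$, with left Haar measure $m_M$, put
$$\beta_M(y,z)=\log\frac{m_M(M\cap U_z)}{m_M(M\cap U_y)}
=\log\frac{[M\cap U_z:M\cap U_y\cap U_z]}{[M\cap U_y:M\cap U_y\cap U_z]}.$$
The two expressions show respectively that
\begin{equation}\label{eq:beta}
\beta_M(x,y)+\beta_M(y,z)=\beta_M(x,z)\qquad\text{and}\qquad|\beta_M(y,z)|\le d(y,z).
\end{equation}

\begin{lem}\label{lem:limit}
Let $(M_n)$ be a sequence of closed subgroups of $H$ which is either decreasing with intersection $M$, or increasing with union dense in the closed subgroup $M$. For compact open subgroups $V'\le V$, we have $[M_n\cap V:M_n\cap V']=[M\cap V:M\cap V']$ for large $n$. In particular $\beta_{M_n}(y,z)\to\beta_M(y,z)$.
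\end{lem}

\begin{proof}
The index $[M\cap V:M\cap V']$ is the number of cosets of $V'$ in $V$ that meet $M$. These finitely many cosets are compact, which settles the first case, and open, which settles the second.
\end{proof}

\subsection{The Lyapunov exponent}

Let $X=\Gamma\backslash G$, with its $G$-invariant probability measure $\mu$. We write $\EE$ for the integral with respect to $\mu$, and we identify $\Gamma$-invariant functions of $g\in G$ with functions of $x=\Gamma g$. The group $G$ acts on $L^2(X)$ by $(\pi(h)f)(x)=f(xh)$. By irreducibility, no factor $G_i$ has a non-zero invariant vector in the subspace $L^2_0(X)$ of functions of mean zero.

Since $\Gamma$ is cocompact, there is a compact open subgroup $K_0\le G$, which we take to be a product of subgroups of the factors, that meets every conjugate of $\Gamma$ trivially. Thus $\Gamma$ acts freely on $G/K_0$, and we can choose a map
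$$y\colon G\to Y\quad\text{with}\quad y(\gamma gk)=\gamma\,y(g)\qquad(\gamma\in\Gamma,\ k\in K_0).$$
The function $d(y(g),y(gh))$ is locally constant on $X\times G$. Hence it is bounded, uniformly in $g$, when $h$ ranges over a compact set. The function
$$D(h)=\EE\,d(y(g),y(gh))$$
on $G$ is symmetric, subadditive and locally bounded.

\begin{de}
The \textbf{Lyapunov exponent} of $h\in G$ is $\lambda(h)=\lim_n D(h^n)/n$.
\end{de}

The function $\lambda$ is conjugation invariant and vanishes on compact subgroups. On an abelian subgroup it is homogeneous and subadditive. Its restriction to a maximal split torus of $G_i$ is therefore given by a seminorm $\lambda_i$ on the corresponding space $\fa_i$, invariant under the Weyl group. That group acts irreducibly, so \emph{$\lambda_i$ is either zero or a norm}.

\subsection{The contraction group of a ray}

Fix $a\in G$. Given $g\in G$ and a compact open subset $E\subset G$ containing $1$, consider the subsets of $Y$ defined by
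$$S_n=y(ga^nE)\qquad\text{and}\qquad T_n=\bigcup_{m\geq n}S_m.$$
The sets $S_n$ are finite, and the compact groups $U_{T_n}$ increase with $n$.

\begin{de}
Let $M_E(g)$ be the closure of $\bigcup_nU_{T_n}$. The \textbf{contraction group} of $a$ at $g$ is $M(g)=\bigcap_EM_E(g)$.
\end{de}

We have $M(\gamma g)=\varphi(\gamma)M(g)\varphi(\gamma)^{-1}$ for $\gamma\in\Gamma$. If $q\in G$ is such that $\{a^{-n}qa^n:n\geq0\}$ is bounded, then $M_E(gq)\geq M_{E'}(g)$ as soon as $E'$ contains all the sets $a^{-n}qa^nE$. The same applies to $q^{-1}$, so that
\begin{equation}\label{eq:Minv}
M(gq)=M(g)\qquad\text{for all such }q.
\end{equation}
By Lemma~\ref{lem:limit}, the function $g\mapsto\beta_{M(g)}(y,z)$ is obtained from locally constant functions by successive pointwise limits, so it is Borel.

\begin{prop}\label{prop:flux}
We have $\EE\,\beta_{M(g)}(y(g),y(ga))=\lambda(a)$.
\end{prop}

\begin{proof}
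The group $M(g)$ is the intersection of a decreasing sequence of groups $M_E(g)$. By Lemma~\ref{lem:limit} and dominated convergence, it suffices to prove the formula for $M_E$, with $E$ fixed. Put $y_n=y(ga^n)\in S_n$. The quantities below are bounded Borel functions on $X$, and their integrals do not change when all indices are shifted.

Let $\Phi(n)=\EE\,\iota(y_0\mid T_n)$. We have $\beta_{U_{T_n}}(y_0,y_1)=\iota(y_0\mid T_n)-\iota(y_1\mid T_n)$. Hence, again by Lemma~\ref{lem:limit} and dominated convergence,
$$\EE\,\beta_{M_E(g)}(y_0,y_1)=\lim_n\big(\Phi(n)-\Phi(n-1)\big)=\lim_n\Phi(n)/n.$$
Since $y_n\in T_n$, we have $\Phi(n)\le D(a^n)$. It remains to show that $\Phi(n)\geq D(a^n)-o(n)$.

The numbers $h_j=\EE\,\iota(S_0\mid S_1\cup\dots\cup S_j)$ decrease to $h=\EE\,\iota(S_0\mid T_1)$, by Lemma~\ref{lem:limit}. Put $P_n=S_0\cup\dots\cup S_{n-1}$. The chain rule gives
$$\EE\,\iota(P_n\mid S_n)=h_1+\dots+h_n\qquad\text{and}\qquad\EE\,\iota(P_n\mid T_n)=nh,$$
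and the difference of these two numbers is $o(n)$. For any non-empty $T$, we have
$$\iota(P_n\mid T)=\iota(y_0\mid T)+\iota(P_n\mid T\cup\{y_0\}),$$
and the last term is decreasing in $T$. As $S_n\subseteq T_n$, we deduce that
$$\iota(y_0\mid S_n)-\iota(y_0\mid T_n)\le\iota(P_n\mid S_n)-\iota(P_n\mid T_n).$$
Finally $d(y_n,y_0)\le\iota(S_n\mid y_n)+\iota(y_0\mid S_n)$, and $\EE\,\iota(S_n\mid y_n)$ does not depend on $n$. Taking integrals, we obtain $D(a^n)\le\Phi(n)+o(n)$.
\end{proof}

\section{The volume cocycle}\label{sec:volume}

Fix an index $i$, and use the notation of Section~\ref{sec:alg} for the factor $G_i$. Let $G'$ be the product of the other factors. Let $\alpha$ be a simple root, $a\in A$ an $\alpha$-singular element, and $M(g)$ the contraction group of $a$. By \eqref{eq:Minv}, the map $g\mapsto M(g)$ is right invariant under
$$Q=Q_\alpha\times G'=C_G(a)N_\alpha.$$

\subsection{Reduction to a character}

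The \textbf{volume cocycle} is the function on $Q\times X$ defined by
$$\omega(q,x)=\beta_{M(g)}(y(g),y(gq)),\qquad x=\Gamma g.$$
By \eqref{eq:beta}, it is bounded in $x$ and satisfies $\omega(qq',x)=\omega(q,x)+\omega(q',xq)$. It vanishes for $q\in Q\cap K_0$. Hence $\chi(q)=\EE\,\omega(q,\cdot)$ is a continuous homomorphism $Q\to\RR$. It is trivial on compact subgroups, and on the perfect groups $G'$ and $L_\alpha$. Its restriction to $Z$ is thus given by a linear form on $\fa$, also denoted by $\chi$. From \eqref{eq:beta} and Proposition~\ref{prop:flux}, we get
\begin{equation}\label{eq:chi}
\chi\le\lambda_i,\qquad\chi(a)=\lambda_i(a),\qquad\chi(\alpha^\vee)=0.
\end{equation}

The next argument is a standard way of exploiting two commuting groups; compare \cite{Sha00}.

\begin{prop}\label{prop:cobound}
There is a real-valued function $F\in L^2_0(X)$ such that, for each $q\in Q$ and almost all $x$,
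\begin{equation}\label{eq:cobound}
F(xq)=F(x)+\omega(q,x)-\chi(q).
\end{equation}
\end{prop}

\begin{proof}
The map $\xi(q)=\omega(q,\cdot)-\chi(q)$ is a continuous $1$-cocycle of $Q$ with values in $L^2_0(X)$. Since $a$ commutes with $L_\alpha$, we have
$$(1-\pi(s))\xi(a)=(1-\pi(a))\xi(s)\qquad(s\in L_\alpha).$$
By Proposition~\ref{prop:tempered}, there is a compactly supported probability measure $m$ on $L_\alpha$ such that $\pi(m)$ has norm $<1$ on $L_0^2(X)$. Integrating the last identity against $m$ gives $\xi(a)=(\pi(a)-1)F$, where $F=-(1-\pi(m))^{-1}\int\xi(s)\,dm(s)$.

The cocycle $\xi'(q)=\xi(q)-(\pi(q)-1)F$ vanishes at $a$, so $\xi'(a^{-n}qa^n)=\pi(a^{-n})\xi'(q)$. For $q\in C_G(a)$, this says that $\xi'(q)$ is fixed by $a$, so it is zero by the Howe--Moore theorem. For $q\in N_\alpha$, the left-hand side tends to $0$, so again $\xi'(q)=0$. Thus $\xi'$ vanishes on $Q$.
\end{proof}

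Notice that $F$ is invariant under $Q\cap K_0$.

\subsection{The tail of the transfer function}

We now show that $F$ is rarely large. From a point where it is large, we move away from the boundary point $gQ$ along a random segment. The function $F$ can only decrease at a controlled rate along that segment, while the endpoint equidistributes as fast as the volume growth of $L_\alpha$ allows. The same use of temperedness gives the optimal mixing time of Ramanujan graphs in \cite{LP16}.

\begin{prop}\label{prop:tail}
Let $\ell\in A\cap L_\alpha$ be such that $\alpha(\ell)>0$ and $b=a\ell\in Z^+$. If $c'>0$ satisfies
$$\lambda_i(b)-\lambda_i(a)<2c'\rho_\alpha(b),$$
then $e^{F/c'}$ is integrable on $X$.
\end{prop}

\begin{proof}
By \eqref{eq:chi} we have $\lambda_i(b)\geq\chi(b)=\lambda_i(a)$. Choose $\delta>0$ such that $\theta=\lambda_i(b)-\lambda_i(a)+\delta$ is smaller than $2c'\rho_\alpha(b)$. Put $K_Q=K_0\cap Q$ and $V=K_0\cap L_\alpha$.

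\medskip\noindent\emph{Step 1. If $n$ is large enough, then for every $g\in G$ the inequality}
\begin{equation}\label{eq:typical}
d(y(g),y(gkb^{-n}))\le n(\lambda_i(b)+\delta)
\end{equation}
\emph{holds for a set of $k\in K_Q$ of measure at least $1/2$.}

Let $u_n(x)=d(y(g),y(gb^{-n}))$. The element $b$ acts ergodically on $X$, by the Howe--Moore theorem. By the subadditive ergodic theorem, $u_n/n$ tends to $\lambda_i(b)$ almost everywhere.

Put $K^-=K_0\cap N_\alpha^-$. As $b\in Z^+$, the elements $b^nk'b^{-n}$, with $k'\in K^-$ and $n\geq0$, lie in a compact set. Moreover $y(gkk')=y(g)$ for $k\in K_Q$ and $k'\in K^-$. Hence there is a constant $C_1$ such that
$$\big|u_n(xkk')-d(y(g),y(gkb^{-n}))\big|\le C_1$$
for all $g$, $k$, $k'$ and $n$. The product map identifies $K_Q\times K^-$ with an open subset of $K_0$, and carries the product of the Haar measures to a multiple of the Haar measure of $G$. Furthermore, $K_0$ acts freely on $X$. So there is $\eta>0$ such that, if the assertion of Step~1 fails for some $n$ and some $g$, then
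$$\mu\{u_n>n(\lambda_i(b)+\delta)-C_1\}\geq\eta.$$
This is impossible for large $n$.

\medskip\noindent\emph{Step 2. There are constants $t_0$ and $C_2$ such that, for large $n$,}
$$\mu\{F>t_0+n\theta\}\le C_2(1+n)^2e^{-2n\rho_\alpha(b)}.$$

Choose $t_0$ such that the set $B=\{F>t_0\}$ has measure at most $1/4$. Let $f=\mathbf 1_B-\mu(B)$, a $V$-invariant vector of $L^2_0(X)$. We have $\chi(kb^{-n})=-n\lambda_i(a)$ for $k\in K_Q$. By \eqref{eq:cobound} and \eqref{eq:beta}, for almost all pairs $(x,k)$ satisfying \eqref{eq:typical} we get
$$F(xkb^{-n})\geq F(x)-n(\lambda_i(b)+\delta)+n\lambda_i(a)=F(x)-n\theta.$$
By Step~1, almost every $x$ with $F(x)>t_0+n\theta$ therefore satisfies
$$\big(\pi(m_{K_Q})\pi(b^{-n})f\big)(x)=\int_{K_Q}f(xkb^{-n})\,dk\geq\tfrac14.$$
On the other hand, $V\le K_Q$ and $a$ commutes with $V$, so that
$$\pi(m_{K_Q})\pi(b^{-n})f=\pi(m_{K_Q})\cdot\pi(m_V)\pi(\ell^{-n})\pi(m_V)\cdot\pi(a^{-n})f.$$
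By Proposition~\ref{prop:tempered}, this vector has norm at most $C(1+n)e^{-n\rho_\alpha(\ell)}$. As $\rho_\alpha(\ell)=\rho_\alpha(b)$, Step~2 follows from Chebyshev's inequality.

\medskip
Since $0<\theta/c'<2\rho_\alpha(b)$, the series $\sum_ne^{n\theta/c'}\mu\{F>t_0+n\theta\}$ converges. This proves the proposition.
\end{proof}

\section{The structure of commensurated subgroups}

\subsection{Proof of the main theorem}

We first establish the main theorem in the language of commensurated subgroups.

\begin{theorem}\label{thm:comm}
Let $\Gamma$ be an irreducible cocompact lattice in a product $G=G_1\times\dots\times G_r$ of groups of type ADEF, and let $\Lambda\le\Gamma$ be an infinite commensurated subgroup. Then there are a partition $\{1,\dots,r\}=I\sqcup J$, with $J\neq\varnothing$, and a compact open subgroup $W\le G_I$, such that $\Lambda$ is commensurable with $\Gamma\cap(G_J\times W)$.
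\end{theorem}

\begin{proof}
Let $H$ be the closure of the image of $\Gamma$ in the symmetric group of $\Gamma/\Lambda$, and let $U$ be the stabiliser in $H$ of the trivial coset. Then $H$ is a \tdlc group, $U$ is compact and open, and the natural map $\varphi\colon\Gamma\to H$ satisfies $\varphi^{-1}(U)=\Lambda$; see \cite[\S3]{SW13}. We use the notation of Section~\ref{sec:contraction}, so that $\Lambda$ is the stabiliser of $o$ in $\Gamma$. Put
$$I=\{i:\lambda_i\neq0\},\qquad J=\{j:\lambda_j=0\},\qquad W=K_0\cap G_I,\qquad\Delta=\Gamma\cap(G_J\times W).$$

\begin{claim}\label{claim:bounded}
For each $i\in I$, the projection $\Lambda_i$ of $\Lambda$ to $G_i$ is bounded.
\end{claim}

Suppose that it is not. The identity component of the Zariski closure of $\Lambda_i$ is then non-trivial. It is normalised by the projection of $\Gamma$, which is Zariski-dense by Borel's density theorem \cite[\S II.4]{Mar91}. Hence $\Lambda_i$ is Zariski-dense. Let $\varepsilon$ be the constant given by Proposition~\ref{prop:density} for $\Lambda_i$.

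Let $c$ be the constant given by Lemma~\ref{lem:norm} for the norm $\lambda_i$, and choose $c'>c$ with $c/c'\geq1-\varepsilon$. Lemma~\ref{lem:norm}(i) provides a simple root $\alpha$ and a regular vector in $\fa^+$. The inequality that this vector satisfies is open and homogeneous, so we may take it in $\nu(A)$ and as divisible as we wish. Its projection to the wall of $\alpha$ is positive on all other simple roots. We thus obtain an $\alpha$-singular element $a\in A$ and an element $\ell\in A\cap L_\alpha$ satisfying the hypotheses of Proposition~\ref{prop:tail}. Let $M$, $\chi$ and $F$ be the objects attached to $a$ in Section~\ref{sec:volume}. By \eqref{eq:chi} and Lemma~\ref{lem:norm}(ii), the homomorphism $\psi=\chi/c'$ satisfies
$$\psi\geq2(1-\varepsilon)\rho^\alpha\qquad\text{on }Z^+.$$

Define a function on $G$ by
$$\tilde F(g)=F(\Gamma g)-\beta_{M(g)}(o,y(g)).$$
Since $\Lambda$ fixes $o$, the function $\tilde F$ is left $\Lambda$-invariant. By \eqref{eq:beta} and \eqref{eq:cobound}, for each $q\in Q$ we have $\tilde F(gq)=\tilde F(g)-\chi(q)$ almost everywhere. The group $\Lambda$ is countable, so after a modification of $\tilde F$ on a null set we may assume that both identities hold everywhere (see \cite[Appendix~B]{Zim84}). As $\chi$ is trivial on $G'$, the function $\tilde F$ descends to $G_i$.

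The term $\beta_{M(g)}(o,y(g))$ is locally bounded. By Proposition~\ref{prop:tail}, the positive function $f=e^{\tilde F/c'}$ is therefore locally integrable on $G_i$. It satisfies $f(\gamma gq)=e^{-\psi(q)}f(g)$ for all $\gamma\in\Lambda_i$ and $q\in Q_\alpha$. This contradicts Proposition~\ref{prop:density}.

\begin{claim}\label{claim:lattice}
The set $J$ is non-empty, the group $\Lambda\cap\Delta$ has finite index in $\Lambda$, and $\Delta$ projects isomorphically onto an irreducible cocompact lattice of $G_J$.
\end{claim}

The first two assertions follow from Claim~\ref{claim:bounded}, since $\Lambda$ is infinite and discrete in $G$. The group $\Delta$ is a cocompact lattice in the open subgroup $G_J\times W$, and it meets $W$ trivially. If $J'$ is a proper subset of $J$, then $\Gamma$ is dense in $G_{J'}\times G_I$, so $\Delta$ is dense in $G_{J'}$.

\begin{claim}\label{claim:orbit}
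The orbit $\Delta o$ is bounded for the pseudo-metric $d$.
\end{claim}

Let $|\cdot|$ be a word length on $G_J$ with respect to a compact generating set. By the Cartan decomposition, every $h\in G_J$ is, up to bounded factors on both sides, a product of powers of finitely many fixed elements of the split tori, with exponents $O(|h|)$. These elements have Lyapunov exponent zero. As $D$ is subadditive, we get $D(h)=o(|h|)$ on $G_J$.

Normalise the Haar measure of $H$ so that $U$ has volume $1$, and let $e_y\in L^2(H)$ be the indicator function of $U_y$. Then $\langle e_y,e_z\rangle=e^{-d(y,z)}$. The group $\Delta$ acts unitarily, by conjugation, on the closed span $\mathcal V$ of the vectors $e_y$. Let $\sigma$ be the induced representation of $G_J$. We realise it on $\Delta$-equivariant, right $W$-invariant maps $G_J\times W\to\mathcal V$, the norm being computed on the open subset $X_J=\Delta\backslash(G_J\times W)$ of $X$, with normalised measure. By Jensen's inequality, the vector $w(g)=e_{y(g)}$ satisfies
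$$\langle\sigma(h)w,w\rangle\geq\exp\big(-D(h)/\mu(X_J)\big)\qquad(h\in G_J).$$
By property~(T), there is a compactly supported probability measure $m$ on $G_J$ such that $\sigma(m)$ has norm $<1$ on the orthogonal complement of the invariant vectors. The last inequality gives $\langle\sigma(m)^nw,w\rangle\geq e^{-o(n)}$, so $w$ does not lie in that complement. Invariant vectors of $\sigma$ are constant maps. Hence there are a $\Delta$-invariant vector $v\in\mathcal V$ and a point $y\in Y$ with $\langle v,e_y\rangle\neq0$.

If $\Delta y$ were unbounded, it would contain a sequence $(y_n)$ with $\langle e_{y_n},e_z\rangle\to0$ for all $z\in Y$. Then $e_{y_n}$ would tend weakly to $0$ in $\mathcal V$, whereas $\langle v,e_{y_n}\rangle=\langle v,e_y\rangle$. Thus $\Delta y$ is bounded, and so is $\Delta o$.

\begin{claim}
The groups $\Lambda$ and $\Delta$ are commensurable.
\end{claim}

By Claim~\ref{claim:orbit}, the indices $[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]$ are uniformly bounded for $\gamma\in\Delta$. By the theorem of Schlichting and Bergman--Lenstra \cite{Sch80,BL89}, it follows that $\Delta$ normalises a subgroup $\Lambda'\le\Gamma$ commensurable with $\Lambda$. By Claim~\ref{claim:lattice}, the normal subgroup $\Lambda'\cap\Delta$ of $\Delta$ is commensurable with $\Lambda$, hence infinite. Margulis' normal subgroup theorem \cite[Chapter~IV]{Mar91} states that a normal subgroup of an irreducible lattice in a group of rank at least two is finite or of finite index. It applies to $\Delta\le G_J$, so $\Lambda'\cap\Delta$ has finite index in $\Delta$.
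\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U\le H$ be a compact open subgroup. The commensurated subgroup $\Lambda=\varphi^{-1}(U)$ has dense image in $U$, so it is infinite. Let $I$, $J$ and $W$ be given by Theorem~\ref{thm:comm}, and let $R$ be the closure of the diagonal image of $\Gamma$ in $H\times G_I$.

The group $R\cap(U\times G_I)$ is the closure of the image of $\Lambda$, and $R\cap(H\times W)$ is the closure of the image of $\Gamma\cap(G_J\times W)$. Both are compact, because these two subgroups of $\Gamma$ are commensurable. Hence the projections $R\to H$ and $R\to G_I$ are proper. They have dense images, so they are surjective, and they are quotient maps.

The kernel of $R\to H$ is a compact normal subgroup of $G_I$. It is central, since each $G_i/Z(G_i)$ is simple and non-compact. Therefore the map $R\to G_I/Z(G_I)$ factors through $H$, and the induced homomorphism $\pi$ has the required properties.
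\end{proof}

\subsection{Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:MZ}]
Let $G$ be the product of the non-compact groups $\bG(\mathcal K_v)$, $v\in S$, and let $\Gamma$ be an $S$-arithmetic subgroup. Since $\bG$ is anisotropic, $\Gamma$ embeds in $G$ as a cocompact lattice \cite[\S I.3.2]{Mar91}. By strong approximation \cite[\S II.6]{Mar91}, the closure of its projection to a proper subproduct has finite index there. Those subproducts have no proper subgroups of finite index, so $\Gamma$ is irreducible. Now apply Theorem~\ref{thm:comm}, and observe that $\Gamma\cap(G_J\time
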